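\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathcal R}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\Cs}{\mathrm C^*}
\newcommand{\Cr}{\mathrm C^*_{\mathrm r}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}

\title[The MF property for reduced group $\mathrm C^*$-algebras]{The MF property for \\ reduced group C$^*$-algebras}
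\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that faithful hyperlinear traces are MF on every separable unital $\Cs$-algebra in the UCT class whose identity representation, after addition of a summand, can be deformed to a weakly nuclear one. It follows that the reduced $\Cs$-algebra of a hyperlinear group is MF whenever the group acts properly on a product of a CAT(0) cube complex and real or complex hyperbolic spaces. This settles the MF problem for the reduced $\Cs$-algebras of all lattices in $\mathrm{SO}(n,1)$, in $\mathrm{SU}(n,1)$, and in products of these groups. We also settle it for every countable subgroup of $\mathrm{GL}_2$ over a field.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
Blackadar and Kirchberg call a separable $\Cs$-algebra \emph{MF} if it embeds into $\prod_n M_{k_n}/\bigoplus_n M_{k_n}$ for some sequence $(k_n)$; see \cite{BK}. For the reduced $\Cs$-algebra of a countable group $G$ one would like the embedding to recover the canonical trace too. This amounts to finding maps $u_n$ from $G$ to the unitary groups $\mathrm U(k_n)$ such that
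\begin{equation}\label{eq:MF}
\begin{gathered}
\|u_n(gh)-u_n(g)u_n(h)\|\to0,\qquad \tr(u_n(g))\to\delta_{g,1},\\
\Big\|\sum_g c_gu_n(g)\Big\|\to\Big\|\sum_g c_g\lambda_G(g)\Big\|
\end{gathered}
\end{equation}
for all $g,h\in G$ and all finitely supported $c:G\to\mathbb C$. Here $\tr$ is the normalised trace and $\lambda_G$ the left regular representation. The last condition is known as strong convergence.

The problem of deciding when $\Cr(G)$ is MF goes back to a question of Voiculescu about free groups \cite{V:survey}, which Haagerup and Thorbj{\o}rnsen answered using random matrices \cite{HT}. Amenable groups were handled by Tikuisis, White and Winter \cite{TWW}. Further examples include semidirect products of amenable groups by free groups \cite{RaS}, limit groups \cite{LM}, virtually special groups \cite{MT}, and various amalgams and graph products \cite{S:amalgam,GKMP}; see \cite{Magee} for a survey. In all these results the group is embedded, up to finite index, into one assembled from simpler pieces. This covers closed hyperbolic $3$-manifolds and some real hyperbolic manifolds of higher dimension. As far as we know, the problem has remained open for general lattices in $\mathrm{SO}(n,1)$, and for every lattice in $\mathrm{SU}(n,1)$ with $n\geq2$ and every irreducible lattice in $\mathrm{SL}_2(\mathbb R)\times\mathrm{SL}_2(\mathbb R)$.

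These lattices are residually finite, so it is easy to arrange the first line of \eqref{eq:MF}. In particular their canonical traces are \emph{hyperlinear}: they factor through the ultrapower $\R^\omega$ of the hyperfinite II$_1$ factor. What is wanted is that they be \emph{MF traces}, which factor through the norm ultrapower $\Q_\omega$ of the universal UHF algebra. The main theorem of \cite{TWW} makes this passage for faithful traces on separable nuclear $\Cs$-algebras satisfying the universal coefficient theorem (UCT). We show that nuclearity is needed only up to a weak form of homotopy. We call $A$ \emph{deformable} if some representation of $A$ on a Hilbert $A$-module which contains the identity representation can be joined to a weakly nuclear representation by finitely many small steps (Definition \ref{def:deformable}).

\begin{mainthm}\label{thm:A}
Let $A$ be a separable, unital, deformable $\Cs$-algebra satisfying the UCT. Then every faithful hyperlinear trace on $A$ is MF.
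\end{mainthm}

\bigskip

Geometry supplies many deformable group $\Cs$-algebras. In the next statement the cube complex may be infinite dimensional or fail to be locally finite, and it may also be a point. Its vertex set carries the edge-path metric. An isometric action is \emph{metrically proper} if each set $\{g\mid d(gx,x)\leq r\}$ is finite.

\begin{mainthm}\label{thm:B}
Let $G$ be a countable hyperlinear group satisfying one of the following conditions.
\begin{enumerate}[(i)]
\item $G$ acts by automorphisms on a CAT(0) cube complex $X_0$ and by isometries on finite dimensional real or complex hyperbolic spaces $X_1,\dots,X_l$, $l\geq0$, and the diagonal action on $X_0\times\dots\times X_l$ is metrically proper.
\item There is a conditionally negative definite function $\psi:G\to[0,\infty)$ with $\sum_g e^{-t\psi(g)}<\infty$ for some $t>0$.
\end{enumerate}
Then $G$ admits maps as in \eqref{eq:MF}. In particular, $\Cr(G)$ is MF.
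\end{mainthm}

Hyperlinearity is necessary for \eqref{eq:MF}, so for groups as in (i) or (ii) the two properties are equivalent. For linear groups hyperlinearity is automatic, and we obtain unconditional results.

\begin{maincor}\label{cor:C}
The following groups $G$ admit maps as in \eqref{eq:MF}, and hence $\Cr(G)$ is MF:
\begin{enumerate}[(i)]
\item discrete subgroups of finite products of groups of the form $\mathrm{SO}(n,1)$, $\mathrm{SU}(n,1)$, or $\mathrm{SL}_2(K)$ with $K$ a local field;
\item countable subgroups of $\mathrm{GL}_2(K)$, for an arbitrary field $K$.
\end{enumerate}
\end{maincor}

Besides real and complex hyperbolic lattices in all dimensions, this includes irreducible lattices of higher rank, such as the Hilbert modular groups and $\mathrm{SL}_2(\mathbb Z[1/p])$. No random matrices or spectral gap estimates enter the proof, even for free groups. As in \cite{HT}, there is a consequence for extension theory.

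\begin{maincor}\label{cor:D}
If $G$ is a non-amenable group covered by Theorem \ref{thm:B} or Corollary \ref{cor:C}, then the Brown--Douglas--Fillmore semigroup $\mathrm{Ext}(\Cr(G))$ is not a group.
\end{maincor}

Our maps $u_n$ are approximate representations, and we do not claim that they can be chosen to be genuine ones, as they can in \cite{LM,MT}. The method also stops short of infinite groups with property (T); see Remark \ref{rem:T}.

\bigskip

We finish the introduction by describing the proof of Theorem \ref{thm:A} and its sources. The strategy is that of \cite{TWW}. There, an embedding into $\R^\omega$ is first lifted to a $^*$-homomorphism on a cone over $A$. The UCT removes the obstruction to closing up the cone, at the price of an auxiliary direct summand. Faithfulness of the trace allows this summand to be borrowed from the map under construction. The necessary changes are spread over many subintervals of $[0,1]$, so that the errors do not add up. Schafhauser recast this argument as a splitting problem for an extension by the trace-kernel ideal $J\subset\Q_\omega$ \cite{S:TWW}, and we use his formulation.

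The first two steps need no nuclearity. They give a completely positive lift $\sigma:A\to\Q_\omega$, and a representation $\rho$ of $A$ on a Hilbert module over a subalgebra of $J$, such that $\sigma\oplus\rho$ is a compact perturbation of a representation (Section \ref{sec:split}). The difficulty lies in the borrowing. The part of $\Q_\omega$ on which $\sigma$ is multiplicative contains a copy of every \emph{weakly nuclear} representation of this kind (Section \ref{sec:absorb}), but there is no reason for it to contain $\rho$. In \cite{Gabe,S:TWW} the algebra is exact and the trace amenable, which lets one work with nuclear maps throughout. The canonical trace of a non-amenable group is never amenable on $\Cr(G)$, so that route is closed.

Our observation is that $\rho$ is needed only where the compact perturbation lives, and can be changed further out. We enlarge $\rho$ to a representation $\rho_0$ and choose a chain $\rho_0,\dots,\rho_m$ with small steps and $\rho_m$ weakly nuclear. The spectrum of a quasicentral approximate unit is then divided into $m$ intervals, and one step of the chain is taken across each of them (Section \ref{sec:interval}). The result is a compact perturbation of $\sigma\oplus\rho_m$ which is multiplicative up to an error independent of $m$. Now $\rho_m$ can be borrowed, and the theorem follows (Section \ref{sec:proof}).

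Interpolation of this sort goes back to Voiculescu's homotopy invariance of quasidiagonality \cite{V:homotopy}, and related lifting results appear in \cite{MaT,CS,Shulman}; the last of these also treats hyperlinear and MF traces under homotopy. Thomsen used a homotopy of representations, together with Fell's absorption principle, to study extensions of $\Cr(\mathbb F_n)$ \cite{Thomsen}. The deformations in Section \ref{sec:groups} come from the circle of ideas around $K$-amenability \cite{Cuntz,JV,GH}.

\section{MF traces, $\Q_\omega$, and deformability}\label{sec:prelim}

\noindent
Fix a free ultrafilter $\omega$ on $\mathbb N$. Let $\Q$ be the universal UHF algebra, $\Q_\omega$ its norm ultrapower, and $\tau_\omega$ the limit trace on $\Q_\omega$. The trace-kernel ideal $J:=\{x\in\Q_\omega\mid\tau_\omega(x^*x)=0\}$ fits into an exact sequence
\begin{equation}\label{eq:TK}
0\longrightarrow J\longrightarrow\Q_\omega\stackrel{q}{\longrightarrow}\R^\omega\longrightarrow0.
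\end{equation}
We abbreviate ``completely positive and contractive'' to c.p.c.

\begin{defn}
A tracial state $\tau$ on a separable unital $\Cs$-algebra $A$ is \emph{hyperlinear} if there is a trace preserving $^*$-homomorphism $(A,\tau)\to\R^\omega$. It is \emph{MF} if there is a unital trace preserving $^*$-homomorphism $(A,\tau)\to\Q_\omega$. A countable group $G$ is \emph{hyperlinear} if the canonical trace on $\Cr(G)$ is.
\end{defn}

When $\tau$ is faithful these $^*$-homomorphisms are isometric. Lifting unitaries to matrix subalgebras of $\Q$ and passing to a subsequence, one sees that the canonical trace on $\Cr(G)$ is MF precisely when there are maps as in \eqref{eq:MF}.

We use Kirchberg's $\varepsilon$-test \cite[Lemma A.1]{Kirchberg} in the following form. Consider countably many unknowns in $\Q_\omega$, each with a prescribed norm bound, and countably many conditions, each asking that a $^*$-polynomial with coefficients in $\Q_\omega$ vanish in norm or in the $2$-seminorm of $\tau_\omega$. If every finite set of conditions has arbitrarily good approximate solutions, then the whole system has an exact solution.

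The next facts are well known; compare \cite{KR,S:TWW,TWW}.

\begin{prop}\label{prop:facts}
\begin{enumerate}[(i)]
\item $\Q_\omega$ has real rank zero. If $p,p'\in\Q_\omega$ are projections with $\tau_\omega(p)<\tau_\omega(p')$, then $p$ is Murray--von Neumann subequivalent to $p'$. If $\tau_\omega(p)>0$, there is an isomorphism $p\Q_\omega p\cong\Q_\omega$ preserving the normalised traces.
\item For each separable $\Cs$-subalgebra $I\subset J$ there is a projection $e\in J$ with $ex=x$ for all $x\in I$.
\item For each separable $\Cs$-subalgebra $S\subset\Q_\omega$ there is a positive contraction $f\in J$ which commutes with $S$ and has $fx=x$ for all $x\in S\cap J$.
\item $K_1(J)=0$ and $K_0(J)$ is divisible.
\end{enumerate}
\end{prop}

\begin{proof}
(i) follows from the corresponding properties of $\Q$, applied coordinatewise.

(ii) Represent a strictly positive contraction $h\in I$ by positive contractions $h_n\in\Q$ with finite spectrum. Put $\delta_n:=\tau_\Q(h_n)^{1/2}+1/n$, and let $e_n$ be the spectral projection of $h_n$ for $(\delta_n,\infty)$. Both $\tau_\Q(e_n)$ and $\|e_nh_n-h_n\|$ are at most $\delta_n$, which tends to $0$ along $\omega$. Take $e:=(e_n)$.

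(iii) A quasicentral approximate unit for $S\cap J$ in $S$ gives approximate solutions, so the $\varepsilon$-test applies.

(iv) We have $K_1(\Q_\omega)=K_1(\R^\omega)=0$, and $q_*$ maps the divisible group $K_0(\Q_\omega)$ onto $K_0(\R^\omega)=\mathbb R$. By the six-term sequence, $K_1(J)=0$ and $K_0(J)\cong\ker q_*$. This kernel is divisible because $\mathbb R$ is torsion-free.
\end{proof}

For a Hilbert $B$-module $H$ we write $\LL(H)$ and $\K(H)$ for the adjointable and the compact operators. Inner products are linear in the second variable. A \emph{representation} of $A$ on $H$ is a $^*$-homomorphism $\pi:A\to\LL(H)$, which need not be unital. It is \emph{weakly nuclear} if, for all $n$ and all $\xi_1,\dots,\xi_n\in H$, the completely positive map
\begin{equation}\label{eq:coeff}
A\to M_n(B),\qquad a\mapsto\big(\langle\xi_i,\pi(a)\xi_j\rangle\big)_{i,j},
\end{equation}
is nuclear, that is, a point-norm limit of compositions of completely positive maps $A\to M_k\to M_n(B)$. It is enough to check this for $\xi_i$ in a set with dense linear span.

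\begin{defn}\label{def:deformable}
A separable unital $\Cs$-algebra $A$ is \emph{deformable} if, for every finite set $\mathcal F\subset A$ and $\eta>0$, there are a countably generated Hilbert $A$-module $E$ and representations $\pi_0,\dots,\pi_m$ of $A$ on $A\oplus E$ such that
\begin{enumerate}[(i)]
\item $\pi_0=\id_A\oplus\pi'$ for some representation $\pi'$ on $E$;
\item $\|\pi_k(a)-\pi_{k-1}(a)\|<\eta$ for $a\in\mathcal F$ and $k=1,\dots,m$;
\item $\pi_m$ is weakly nuclear.
\end{enumerate}
\end{defn}

No bound is imposed on $m$, and the differences in (ii) need not be compact. Nuclear algebras are deformable, with $E=0$. A deformation of the identity induces a deformation of any other representation.

\begin{lemma}\label{lem:chain}
Let $A$ be deformable and let $\rho$ be a representation of $A$ on a countably generated Hilbert $I$-module $H$. Given a finite set $\mathcal F\subset A$ and $\eta>0$, there are a countably generated Hilbert $I$-module $H'$ and representations $\rho_0,\dots,\rho_m$ of $A$ on $H\oplus H'$, with $m\geq1$, such that $\rho_0$ has the form $\rho\oplus\rho'$, the representation $\rho_m$ is weakly nuclear, and $\|\rho_k(a)-\rho_{k-1}(a)\|<\eta$ for $a\in\mathcal F$ and $k=1,\dots,m$.
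\end{lemma}

\begin{proof}
Take $\pi_0,\dots,\pi_m$ as in Definition \ref{def:deformable}, repeating a term if necessary so that $m\geq1$. Let $\rho_k:=(\pi_k\otimes1)\oplus0$ on
\[
\big((A\oplus E)\otimes_\rho H\big)\oplus(1-\rho(1_A))H\ \cong\ H\oplus(E\otimes_\rho H).
\]
Only weak nuclearity needs comment. At elementary tensors $\xi_i\otimes\zeta_i$, the map \eqref{eq:coeff} for $\rho_m$ is the map \eqref{eq:coeff} for $\pi_m$ followed by the completely positive map $(b_{ij})\mapsto(\langle\zeta_i,\rho(b_{ij})\zeta_j\rangle)$. It is therefore nuclear.
\end{proof}

\section{A stable splitting}\label{sec:split}

\noindent
This section contains the only use of the UCT. The argument is that of \cite{S:TWW}, with ordinary extension theory in place of its nuclear version. It is convenient to work with a non-unital embedding.

\begin{notation}\label{not:cover}
In Sections \ref{sec:split} and \ref{sec:absorb}, $A$ is a separable $\Cs$-subalgebra of $\R^\omega$ which has a unit $1_A\neq1_{\R^\omega}$, and $\tilde A:=A+\mathbb C1_{\R^\omega}\cong A\oplus\mathbb C$. Representations of $A$ are extended unitally to $\tilde A$; this preserves weak nuclearity. A \emph{cover} is a separable $\Cs$-subalgebra $S\subset\Q_\omega$ containing $1$ with $q(S)=\tilde A$. We set $I_S:=S\cap J$, and let $S$ act on the Hilbert $I_S$-module $I_S$ by left multiplication.
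\end{notation}

Adjoining countably many elements of $q^{-1}(\tilde A)$ to a cover produces another cover.

\begin{prop}\label{prop:split}
Suppose that $A$ satisfies the UCT. Then there are a cover $S$, a c.p.c.\ map $\sigma:A\to S$ with $q\circ\sigma=\id_A$, a representation $\rho$ of $A$ on a countably generated Hilbert $I_S$-module $H$, and a representation $\rho_+$ of $A$ on $I_S\oplus H$, such that
\begin{equation}\label{eq:split}
\rho_+(a)-\sigma(a)\oplus\rho(a)\in\K(I_S\oplus H),\qquad a\in A.
\end{equation}
\end{prop}

\begin{proof}
Start with any cover and take $f$ for it as in Proposition \ref{prop:facts} (iii). The c.p.c.\ map $s\mapsto(1-f)s$ on this cover vanishes on its intersection with $J$. So it induces a c.p.c.\ map $\sigma:A\to\Q_\omega$, and $q\circ\sigma=\id_A$.

Let $S_0$ be a cover containing $\sigma(A)$. The groups $K_*(J)$ are the direct limits of the countable groups $K_*(I_S)$ over all covers $S$. By Proposition \ref{prop:facts} (iv) we can therefore choose covers $S_0\subset S_1\subset\cdots$ such that the inclusion $I_{S_n}\subset I_{S_{n+1}}$ kills $K_1(I_{S_n})$, kills the kernel of $K_0(I_{S_n})\to K_0(J)$, and makes each element of $K_0(I_{S_n})$ divisible by every positive integer. Let $S$ be the closure of $\bigcup_nS_n$ and put $I:=I_S$, which is the closure of $\bigcup_nI_{S_n}$. Then $K_1(I)=0$, the group $K_0(I)$ is divisible, and $K_0(I)\to K_0(J)$ is injective.

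The extension
\begin{equation}\label{eq:ext}
0\longrightarrow I\longrightarrow I+\sigma(A)\longrightarrow A\longrightarrow0
\end{equation}
is semisplit, so it has a class in $KK^1(A,I)$. Since $K_*(I)$ is divisible, the UCT says that this class is determined by the two boundary maps in $K$-theory. The exponential map vanishes because $K_1(I)=0$. Comparison with \eqref{eq:TK} shows that the index map, followed by the injection $K_0(I)\to K_0(J)$, factors through $K_1(\R^\omega)=0$. Hence the class of \eqref{eq:ext} is zero.

By Kasparov's theorem, $KK^1(A,I)$ is the group of semisplit extensions of $A$ by $I\otimes\K$, up to unitary equivalence and addition of split extensions \cite[Sections 15.6, 15.7 and 17.6]{Blackadar}. Thus the Busby map induced by $\sigma\oplus0:A\to\LL(I\oplus\ell^2(I))$ lifts to a representation once a suitable representation has been added to it. Including the zero summand in $\rho$ gives \eqref{eq:split}.
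\end{proof}

\section{Interpolation across the interval}\label{sec:interval}

\noindent
The next lemma changes a $^*$-homomorphism modulo an ideal. The point is that the estimate does not involve the number of steps.

\begin{lemma}\label{lem:interval}
Let $A$ and $B$ be separable $\Cs$-algebras, $\mathcal F\subset A$ a finite set, $\eta>0$ and $m\geq1$. Let $T_0,\dots,T_m:A\to\mathcal M(B)$ be c.p.c.\ maps, and write $\dot T_k$ for the induced maps into $\mathcal M(B)/B$. Suppose that $T_0$ and all the $\dot T_k$ are $^*$-homomorphisms, and that
\[
\|\dot T_k(a)-\dot T_{k-1}(a)\|\leq\eta,\qquad a\in\mathcal F,\ k=1,\dots,m.
\]
Then there is a c.p.c.\ map $T:A\to\mathcal M(B)$ with $\dot T=\dot T_m$ and
\[
\|T(ab)-T(a)T(b)\|<\eta^2,\qquad a,b\in\mathcal F.
\]
\end{lemma}

\begin{proof}
Let $D$ be the unital $\Cs$-algebra generated by $B$ and the ranges of the $T_k$. Let $(e_n)$ be an approximate unit of positive contractions for $B$ which is quasicentral in $D$. Let $h_0,\dots,h_m$ be the partition of unity on $[0,1]$ with $h_k(1-j/m)=\delta_{jk}$, linear between these points. Define c.p.c.\ maps
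\[
T^{(n)}(a):=\sum_{k=0}^m h_k(e_n)^{1/2}\,T_k(a)\,h_k(e_n)^{1/2}.
\]
Since $h_k(0)=\delta_{km}$, each $T^{(n)}$ agrees with $T_m$ modulo $B$.

The element $e:=(e_n)$ of $D_\infty:=\ell^\infty(D)/c_0(D)$ commutes with $D$ and acts as a unit on $B$. So there is a $^*$-homomorphism
\[
\Gamma:C([0,1],D)\to D_\infty,\qquad h\otimes x\mapsto h(e)x,
\]
and it vanishes on $C_0([0,1),B)$. Put $\gamma_t:=\sum_kh_k(t)T_k$. For $a,b\in\mathcal F$, the sequence $(T^{(n)}(ab)-T^{(n)}(a)T^{(n)}(b))_n$ represents $\Gamma(d)$, where
\[
d(t):=\gamma_t(ab)-\gamma_t(a)\gamma_t(b).
\]
As $\gamma_1=T_0$ is multiplicative, $d\in C_0([0,1),D)$. Consequently
\[
\|\Gamma(d)\|\leq\operatorname{dist}\big(d,C_0([0,1),B)\big)=\sup_t\|d(t)+B\|.
\]
For each $t$ we have $\gamma_t=cT_k+(1-c)T_{k-1}$ for some $k$ and some $c\in[0,1]$, and then
\[
d(t)+B=c(1-c)\big(\dot T_k(a)-\dot T_{k-1}(a)\big)\big(\dot T_k(b)-\dot T_{k-1}(b)\big).
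\]
Hence $\|\Gamma(d)\|\leq\eta^2/4$, and we may take $T:=T^{(n)}$ for large $n$.
\end{proof}

\section{An absorption lemma}\label{sec:absorb}

\noindent
We return to Notation \ref{not:cover} and show that a weakly nuclear summand can be found inside $\Q_\omega$. This is a variant of the absorption theorems in \cite{DE,EK}. We give a direct proof by excision and comparison, a technique used by Matui and Sato for property (SI) \cite{MS}, so that it is clear that nothing is required of $A$ or of its embedding. The first step treats pure states.

\begin{lemma}\label{lem:pure}
Let $S$ be a cover and $\varphi$ a pure state on $\tilde A$. There is a partial isometry $v\in J$ such that $I_Sv=0$, the projection $v^*v$ acts as a unit on $I_S$, and
\[
v^*sv=\varphi(q(s))\,v^*v,\qquad s\in S.
\]
\end{lemma}

\begin{proof}
Fix a projection $e\in J$ acting as a unit on $I_S$. Let $\mathcal G\subset S$ be a finite set of contractions in the kernel of $\varphi\circ q$, and let $0<\varepsilon<1$. By the $\varepsilon$-test, it suffices to find $v\in\Q_\omega$ with $v^*v=e$, $I_Sv=0$ and $\|v^*sv\|\leq3\varepsilon$ for $s\in\mathcal G$.

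Pure states can be excised \cite{AAP}: there is a positive element $z_0\in\tilde A$ of norm one with $\|z_0q(s)z_0\|<\varepsilon$ for $s\in\mathcal G$. Lift $z_0$ to a positive contraction $z\in S$. Choose a continuous $g:[0,1]\to[0,1]$ supported in $[1-\varepsilon,1]$ with $g(1)=1$, and set
\[
y:=g(z)(1-e)g(z).
\]
We have $I_Sy=0$, because $I_Sg(z)\subset I_S$. Also $q(y)=g(z_0)^2\neq0$, so $\tau_\omega(y)>0$. By real rank zero, $\overline{y\Q_\omega y}$ contains a projection $p$ with $\tau_\omega(p)>0=\tau_\omega(e)$. Choose $v$ with $v^*v=e$ and $vv^*\leq p$.

Then $I_Sv=0$, and $\|zv-v\|\leq\varepsilon$ since $v\in\overline{g(z)\Q_\omega}$. For $s\in\mathcal G$ the element $zsz$ is within $\varepsilon$ of $I_S$. Therefore $\|v^*sv\|\leq\|v^*zszv\|+2\varepsilon\leq3\varepsilon$.
\end{proof}

\begin{lemma}\label{lem:module}
Let $S$ be a cover, put $I:=I_S$, and let $\pi$ be a weakly nuclear representation of $A$ on a countably generated Hilbert $I$-module $H$. There is a linear right $I$-module map $V:H\to J$ such that $IV(H)=0$ and
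\[
V(\xi)^*V(\zeta)=\langle\xi,\zeta\rangle,\qquad sV(\xi)=V(\pi(q(s))\xi),\qquad\xi,\zeta\in H,\ s\in S.
\]
\end{lemma}

\begin{proof}
Let $(\xi_i)$ be a dense sequence in $H$. We first find $r_i\in\Q_\omega$ with
\begin{equation}\label{eq:ri}
Ir_i=0,\qquad r_i^*sr_j=\langle\xi_i,\pi(q(s))\xi_j\rangle,\qquad s\in S,\ i,j\in\mathbb N.
\end{equation}
By the $\varepsilon$-test it is enough to do so for $i,j\leq n$, with the second condition holding approximately on a finite subset of $S$. The case $s=1$ provides the norm bounds.

The map $\Phi:\tilde A\to M_n(I)$ given by \eqref{eq:coeff} is a point-norm limit of maps $\beta\circ\alpha$, with $\alpha:\tilde A\to M_k$ and $\beta:M_k\to M_n(I)$ completely positive. Factorising the positive matrix $(\beta(e_{bc}))_{b,c}$ gives finitely many $x_{u,b,i}\in I$ with
\[
\beta(e_{bc})_{ij}=\sum_u x_{u,b,i}^*x_{u,c,j}.
\]
The map $\alpha$ corresponds to a positive functional on $M_k(\tilde A)$, which is a weak$^*$ limit of positive combinations of pure states. So $\alpha$ is a point-norm limit of finite sums of maps $a\mapsto(\varphi(d_b^*ad_c))_{b,c}$, where $\varphi$ is a pure state on $\tilde A$ and $d_b\in\tilde A$. After relabelling and lifting the $d_b$, we see that $\Phi$ is a point-norm limit of maps $\Phi'$ of the form
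\[
\Phi'(q(s))_{ij}=\sum_{t=1}^N\sum_{b,c=1}^k\varphi_t\big(q(d_{t,b}^*\,s\,d_{t,c})\big)\,x_{t,b,i}^*x_{t,c,j},\qquad s\in S,
\]
with $\varphi_t$ pure, $d_{t,b}\in S$ and $x_{t,b,i}\in I$.

Fix such a $\Phi'$. For $t=1,\dots,N$ in turn, obtain $v_t$ by applying Lemma \ref{lem:pure} to $\varphi_t$ and the cover $\Cs(S,v_1,\dots,v_{t-1})$. If $t'<t$, then $v_{t'}^*S$ lies in the intersection of this cover with $J$, so $v_{t'}^*Sv_t=0$. Hence the elements
\[
r_i:=\sum_{t,b}d_{t,b}\,v_t\,x_{t,b,i}
\]
satisfy $Ir_i=0$ and $r_i^*sr_j=\Phi'(q(s))_{ij}$ for all $s\in S$. These are the required approximate solutions, so \eqref{eq:ri} can be solved.

For a solution, $r_i^*r_i\in I$ forces $r_i\in J$, and $\|r_i-r_j\|=\|\xi_i-\xi_j\|$. Thus $\xi_i\mapsto r_i$ extends continuously to $V:H\to J$, with $IV(H)=0$ and
\[
V(\xi)^*sV(\zeta)=\langle\xi,\pi(q(s))\zeta\rangle.
\]
For $w:=sV(\xi)-V(\pi(q(s))\xi)$ this identity gives $w^*w=0$. Linearity and the module property follow by the same computation.
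\end{proof}

For $S$, $I$, $H$ and $\pi$ as above, consider the pullback $\Cs$-algebra
\[
\mathcal E_\pi:=\big\{\big(s\oplus\pi(q(s))+k,\ q(s)\big)\ \big|\ s\in S,\ k\in\K(I\oplus H)\big\}\subset\LL(I\oplus H)\oplus\tilde A.
\]

\begin{lemma}\label{lem:absorb}
If $\pi$ is weakly nuclear, there is a $^*$-homomorphism $\Lambda:\mathcal E_\pi\to\Q_\omega$ with $q(\Lambda(X,a))=a$ for all $(X,a)\in\mathcal E_\pi$.
\end{lemma}

\begin{proof}
Take $V$ from Lemma \ref{lem:module} and define $W:I\oplus H\to J$ by $W(x\oplus\xi):=x+V(\xi)$. Since $IV(H)=0$, this is a right $I$-module map with $W(\xi)^*W(\zeta)=\langle\xi,\zeta\rangle$. It therefore induces a $^*$-homomorphism $\kappa:\K(I\oplus H)\to J$ taking the rank one operator $\xi\langle\zeta,\cdot\rangle$ to $W(\xi)W(\zeta)^*$. Checking on rank one operators, we find that
\begin{equation}\label{eq:kappa}
\kappa(x\oplus0)=x,\qquad s\,\kappa(k)=\kappa\big((s\oplus\pi(q(s)))k\big)
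\end{equation}
for $x\in I$, $s\in S$ and $k\in\K(I\oplus H)$. Set
\[
\Lambda\big(s\oplus\pi(q(s))+k,\ q(s)\big):=s+\kappa(k).
\]
Two expressions for the same element of $\mathcal E_\pi$ differ by moving some $x\in I$ from $s$ to $k$. So $\Lambda$ is well defined by the first identity in \eqref{eq:kappa}. It is $^*$-linear, and it is multiplicative by the second identity and its adjoint. Finally $q\circ\kappa=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:proof}

\noindent
The three preceding sections combine to give a lifting theorem.

\begin{thm}\label{thm:lift}
Let $A$ be a separable, unital, deformable $\Cs$-algebra satisfying the UCT, and let $\theta:A\to\R^\omega$ be an injective $^*$-homomorphism with $\theta(1_A)\neq1$. Then there is a $^*$-homomorphism $\Psi:A\to\Q_\omega$ with $q\circ\Psi=\theta$.
\end{thm}

\begin{proof}
Identify $A$ with $\theta(A)$. Take $S$, $\sigma$, $H$, $\rho$ and $\rho_+$ from Proposition \ref{prop:split}, and put $I:=I_S$. Fix a finite set $\mathcal F\subset A$ and $\eta>0$. Lemma \ref{lem:chain} gives representations $\rho_0=\rho\oplus\rho',\rho_1,\dots,\rho_m$ on $H\oplus H'$. The algebra $B:=\K(I\oplus H\oplus H')$ is separable, with $\mathcal M(B)=\LL(I\oplus H\oplus H')$. Define c.p.c.\ maps $A\to\mathcal M(B)$ by
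\[
T_0:=\rho_+\oplus\rho',\qquad T_k:=\sigma\oplus\rho_k,\quad k=1,\dots,m.
\]
The map $T_0$ is a $^*$-homomorphism, and by \eqref{eq:split} it agrees with $\sigma\oplus\rho_0$ modulo $B$. Since $\sigma$ is multiplicative modulo $I$, every $T_k$ is multiplicative modulo $B$. Consecutive maps are $\eta$-close on $\mathcal F$ modulo $B$. Lemma \ref{lem:interval} now yields a c.p.c.\ map $T:A\to\mathcal M(B)$ such that
\begin{align}
T(a)-\sigma(a)\oplus\rho_m(a)&\in B,&&a\in A,\label{eq:T1}\\
\|T(ab)-T(a)T(b)\|&<\eta^2,&&a,b\in\mathcal F.\label{eq:T2}
\end{align}

By \eqref{eq:T1}, the pair $(T(a),a)$ lies in $\mathcal E_{\rho_m}$. As $\rho_m$ is weakly nuclear, Lemma \ref{lem:absorb} provides $\Lambda:\mathcal E_{\rho_m}\to\Q_\omega$. The map
\[
\Psi_{\mathcal F,\eta}(a):=\Lambda(T(a),a)
\]
is c.p.c., agrees with $\sigma$ modulo $J$, and by \eqref{eq:T2} is multiplicative on $\mathcal F$ up to $\eta^2$.

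Since $\mathcal F$ and $\eta$ were arbitrary, the $\varepsilon$-test applies, with the values on a countable dense $\mathbb Q[i]$-$^*$-subalgebra of $A$ as unknowns. It gives a contractive $^*$-homomorphism on that subalgebra which agrees with $\sigma$ modulo $J$. Its continuous extension is the required $\Psi$.
\end{proof}

Now let $\tau$ be a faithful hyperlinear trace on $A$, realised by $\theta_0:A\to\R^\omega$. Faithfulness makes $\theta_0$ injective. Apply Theorem \ref{thm:lift} to
\[
\theta_0\oplus0:A\to M_2(\R^\omega)\cong\R^\omega.
\]
The resulting $\Psi:A\to\Q_\omega$ has $\tau_\omega\circ\Psi=\frac12\tau$. Viewed as a map into $\Psi(1_A)\Q_\omega\Psi(1_A)\cong\Q_\omega$, it is unital and induces $\tau$. This proves Theorem \ref{thm:A}. \qed

\section{Consequences: Lattices and linear groups}\label{sec:groups}

\noindent
For a group $\Cs$-algebra, deformability can be checked using unitary representations. In this section weak containment always refers to the underlying discrete group. A representation of $G$ is \emph{tempered} if it is weakly contained in $\lambda_G$.

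\begin{defn}\label{def:accessible}
A unitary representation $\pi$ of a group $G$ is \emph{accessible} if, for every finite set $F\subset G$ and $\eta>0$, there are unitary representations $u_0,\dots,u_m$ of $G$ on a common Hilbert space such that $u_0$ has an invariant unit vector, $u_m$ is weakly contained in $\pi$, and $\|u_k(g)-u_{k-1}(g)\|<\eta$ for $g\in F$ and $k=1,\dots,m$.
\end{defn}

Accessibility is preserved by pulling back along group homomorphisms, and it passes to any representation which weakly contains $\pi$. It is also preserved by finite tensor products: given chains $(u_k)_{k\leq m}$ and $(u'_j)_{j\leq m'}$, run first through the $u_k\otimes u_0'$ and then through the $u_m\otimes u_j'$.

\begin{prop}\label{prop:group}
Let $G$ be a countable group such that $\lambda_G$ is accessible. Then $\Cr(G)$ is deformable. If in addition $G$ is hyperlinear and has the Haagerup property, then $G$ admits maps as in \eqref{eq:MF}.
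\end{prop}

\begin{proof}
Put $A:=\Cr(G)$ and $\lambda:=\lambda_G$. Take a chain $u_0,\dots,u_m$ on $\mathcal H$ with $u_m$ tempered. Passing to the subspace generated by the invariant vector under all the $u_k$, we may assume $\mathcal H$ is separable. By Fell's absorption principle,
\[
\pi_k(\lambda(g)):=\lambda(g)\otimes u_k(g)
\]
defines a representation of $A$ on the Hilbert $A$-module $A\otimes\mathcal H$. The invariant vector splits off $\id_A$ from $\pi_0$. Since $\mathbb C[G]$ is dense in $A$, condition (ii) of Definition \ref{def:deformable} holds for a suitable choice of the finite set and tolerance in Definition \ref{def:accessible}.

For weak nuclearity of $\pi_m$ it suffices to show that, for $\zeta_1,\dots,\zeta_n\in\mathcal H$, the map
\begin{equation}\label{eq:multiplier}
A\to A\otimes M_n,\qquad\lambda(g)\mapsto\lambda(g)\otimes\big(\langle\zeta_i,u_m(g)\zeta_j\rangle\big)_{i,j},
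\end{equation}
is nuclear. As $u_m$ is tempered, the matrix valued function in \eqref{eq:multiplier} is a pointwise limit of finite sums of functions of the same kind coming from $\lambda$. The corresponding completely positive maps converge in the point-norm topology, so we may assume $u_m=\lambda$. In this case the unitary $b\otimes\delta_h\mapsto\lambda(h)b\otimes\delta_h$ on $A\otimes\ell^2(G)$ conjugates $1\otimes\lambda$ to $\lambda\otimes\lambda$. The representation $1\otimes\lambda$ is weakly nuclear, because at elementary tensors its maps \eqref{eq:coeff} factor through $M_n$.

If $G$ has the Haagerup property, then $\Cr(G)$ satisfies the UCT, by the work of Higson and Kasparov \cite{HK} and Tu \cite[Proposition 10.7]{Tu}. The canonical trace is faithful, so Theorem \ref{thm:A} applies.
\end{proof}

We use two sources of accessible representations. The first is the deformation of Guentner and Higson \cite{GH}, which extends that of Julg and Valette for trees \cite{JV}. We recall the construction, since we need it without any restriction on the dimension.

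\begin{lemma}\label{lem:cube}
If $G$ acts by automorphisms on a CAT(0) cube complex with vertex set $Y$, then the permutation representation $\pi$ on $\ell^2(Y)$ is accessible.
\end{lemma}

\begin{proof}
Let $r\in\mathbb R$ and let $(x,y)$ be an oriented edge. The oriented edges $(x',y')$ which cross the same hyperplane in the same direction are pairwise disjoint. Define a unitary $c_r(x,y)$ on $\ell^2(Y)$ by
\[
\delta_{y'}\mapsto\cos(r)\delta_{y'}+\sin(r)\delta_{x'},\qquad\delta_{x'}\mapsto\cos(r)\delta_{x'}-\sin(r)\delta_{y'}
\]
for all these edges, with the remaining basis vectors fixed. Then $c_r(y,x)=c_r(x,y)^{-1}$.

The unitaries attached to two crossing hyperplanes commute. Indeed, a vertex adjacent to both hyperplanes lies in a square dual to both. So $Y$ is partitioned into squares, on which the two unitaries act in different factors of $\mathbb C^2\otimes\mathbb C^2$, and edges and points, on which at least one of them is the identity.

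The complex is simply connected, so the product of these unitaries along an edge path from $x$ to $y$ depends only on the endpoints. Call it $c_r(x,y)$. We have $c_r(x,y)c_r(y,z)=c_r(x,z)$ and $\pi(g)c_r(x,y)\pi(g)^*=c_r(gx,gy)$. Hence, for a fixed vertex $o$,
\[
u_r(g):=c_r(o,go)\pi(g)
\]
is a unitary representation, and $r\mapsto u_r(g)$ is norm continuous for each $g$. For $r=0$ it equals $\pi$. When $\sin(r)=1$ we have $c_r(x,y)\delta_y=\delta_x$ for all $x,y$, so $\delta_o$ is invariant. Sampling the path finely between these two values gives the required chain.
\end{proof}

The second source is integrability of matrix coefficients. Conditionally negative definite functions are understood to be symmetric and to vanish at the identity.

\begin{lemma}\label{lem:integrable}
Let $L$ be a second countable, unimodular, locally compact group. Suppose that $\psi:L\to[0,\infty)$ is continuous and conditionally negative definite, and that $e^{-t\psi}$ is integrable for some $t>0$. Then the regular representation $\lambda_L$ on $L^2(L)$ is accessible.
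\end{lemma}

\begin{proof}
Fix a finite set $F\subset L$ and $\delta>0$. By Schoenberg's theorem $e^{-\varepsilon\psi}$ is positive definite for $\varepsilon>0$. Let $\pi$ be its GNS representation, with cyclic unit vector $\xi$, where $\varepsilon$ is so small that $\|\pi(g)\xi-\xi\|\leq\delta$ for $g\in F$.

Let $P$ be the projection onto $\mathbb C\xi$. For $g\in F$, the operator $\pi(g)$ is within $2\delta$ of $P+(1-P)\pi(g)(1-P)$. The infinite multiples of these block diagonal operators absorb a one dimensional identity summand, by a unitary independent of $g$. So, writing $\Pi:=\pi^{\oplus\infty}$, the representations $1\oplus\Pi$ and $\Pi$ are unitarily equivalent up to $4\delta$ on $F$.

Choose an integer $m\geq t/\varepsilon$ and put $u_k:=\bigoplus_{j=k}^m\Pi^{\otimes j}$, where $\Pi^{\otimes0}=1$. For $k<m$,
\[
u_k=\big(\Pi^{\otimes k}\otimes(1\oplus\Pi)\big)\oplus u_{k+2},\qquad u_{k+1}=\big(\Pi^{\otimes k}\otimes\Pi\big)\oplus u_{k+2},
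\]
with $u_{m+1}$ the empty sum. After successive conjugations, the $u_k$ act on one space and consecutive ones are $4\delta$-close on $F$. The representation $u_0$ has an invariant vector, and $u_m$ is a multiple of $\pi^{\otimes m}$.

Since $\psi^{1/2}$ is subadditive, $\psi(a^{-1}gb)\geq\frac12\psi(g)-C_{a,b}$ for $a,b,g\in L$. So the coefficients of $\pi^{\otimes m}$ at tensor products of translates of $\xi$ are bounded by multiples of $e^{-m\varepsilon\psi/2}\in L^2(L)$. A continuous, square integrable, positive definite function is a coefficient of $\lambda_L$ \cite[13.8.6]{Dixmier}. Thus each vector in a dense subspace generates a subrepresentation of $\pi^{\otimes m}$ which is contained in $\lambda_L$, and $u_m$ is weakly contained in $\lambda_L$.
\end{proof}

The distance functions of real and complex hyperbolic spaces are conditionally negative definite \cite{FH}, and so is the edge-path metric of a CAT(0) cube complex \cite{NR}.

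\begin{prop}\label{prop:product}
Let $G$ be a countable group acting by automorphisms on a CAT(0) cube complex. Let $L$ be the product of the isometry groups of real or complex hyperbolic spaces $X_1,\dots,X_l$, and let $\iota:G\to L$ be a homomorphism. Suppose that for each vertex stabiliser $G_y$, either $G_y$ is amenable, or $\iota|_{G_y}$ has amenable kernel and discrete image. Then $\lambda_G$ is accessible.
\end{prop}

\begin{proof}
Fix $x_i\in X_i$. Volumes of balls in $X_i$ grow at most exponentially, so Lemma \ref{lem:integrable} applies to $L$ with $\psi(g):=\sum_id(gx_i,x_i)$. Together with Lemma \ref{lem:cube}, this shows that
\[
\ell^2(Y)\otimes(\lambda_L\circ\iota)\ \cong\ \bigoplus_{y\in G\backslash Y}\operatorname{Ind}_{G_y}^G\big(\lambda_L\circ\iota|_{G_y}\big)
\]
is accessible, where $Y$ is the vertex set. Each $\lambda_L\circ\iota|_{G_y}$ is a tempered representation of $G_y$. This is automatic if $G_y$ is amenable. Otherwise it is a multiple of the regular representation of a quotient of $G_y$ by an amenable normal subgroup. Induction preserves temperedness, so the displayed representation is weakly contained in $\lambda_G$.
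\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
In case (i), each vertex stabiliser acts metrically properly on $X_1\times\dots\times X_l$. It therefore has finite kernel and discrete image in $L$, and $\lambda_G$ is accessible by Proposition \ref{prop:product}. The sum of the displacements of base points in $X_0,\dots,X_l$ is a proper conditionally negative definite function, so $G$ has the Haagerup property. In case (ii), $\psi$ is proper and Lemma \ref{lem:integrable} applies with $L=G$. In both cases Proposition \ref{prop:group} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
By Mal'cev's theorem, finitely generated subgroups of the groups in question are residually finite. So all these groups are hyperlinear.

(i) Such a group acts metrically properly on a finite product of hyperbolic spaces and Bruhat--Tits trees. A finite product of trees is a CAT(0) cube complex, so Theorem \ref{thm:B} applies.

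(ii) A diagonal argument shows that \eqref{eq:MF} passes to increasing unions of groups, so we may assume that $G$ is finitely generated. Countable subgroups of $\mathrm{GL}_2(K)$ have the Haagerup property \cite{GHW}. By Proposition \ref{prop:group}, it remains to show that $\lambda_G$ is accessible.

Let $R$ be the ring generated by the matrix entries of the elements of $G$. It is a finitely generated domain, and we may take $K$ to be its field of fractions. Let $k$ be the algebraic closure in $K$ of the prime field; this is a finite field or a number field. Following Alperin and Shalen \cite{AS}, we choose discrete valuations $\nu_1,\dots,\nu_r$ on $K$ such that
\begin{equation}\label{eq:integral}
z\in R,\quad\nu_1(z),\dots,\nu_r(z)\geq0\quad\Longrightarrow\quad z\text{ is integral over the prime ring.}
\end{equation}
To do so in characteristic zero, use Noether normalisation to make $R[1/N]$ integral over a polynomial ring $\mathbb Z[1/N][t_1,\dots,t_d]$ for some $N$. Take all extensions to $K$ of the Gauss valuations at the primes dividing $N$ and, if $d>0$, of the valuation $-\deg$. For $z$ as in \eqref{eq:integral}, the coefficients of the minimal polynomial of $z$ over $\mathbb Q(t_1,\dots,t_d)$ lie in the polynomial ring and have nonnegative valuations. So they are integers. In characteristic $p$ the same argument works with $\mathbb F_p[t_1,\dots,t_d]$ and $-\deg$ alone.

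Each $\nu_i$ gives an action of $\mathrm{GL}_2(K)$ on a tree, with vertex stabilisers conjugate to $K^\times\mathrm{GL}_2(\mathcal O_i)$, where $\mathcal O_i$ is the valuation ring \cite[Chapter II]{Serre}. Let $G$ act on the product of these trees. In characteristic $p$, let $L$ be trivial. In characteristic zero, extend each of the finitely many embeddings $k\to\mathbb C$ to an embedding of $K$. These define a homomorphism $\iota$ from $G$ to a finite product of copies of $\mathrm{PGL}_2(\mathbb C)$, each acting on real hyperbolic $3$-space. The kernel of $\iota$ consists of scalars.

We check the hypothesis of Proposition \ref{prop:product} for a vertex stabiliser $G_y$. Put $\chi(g):=\Tr(g)^2/\det(g)$. For $g\in G_y$ we have $\chi(g)\in R$ and $\nu_i(\chi(g))\geq0$ for all $i$. By \eqref{eq:integral}, $\chi(g)$ lies in $k$ and is integral over the prime ring. If the image of $G_y$ in $\mathrm{PGL}_2$ is not Zariski dense, then $G_y$ is virtually solvable and so amenable. This is always so in characteristic $p$, since then the non-constant regular function $\chi$ on $\mathrm{PGL}_2$ takes finitely many values on $G_y$.

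Suppose finally that the characteristic is zero and the image is Zariski dense. The three dimensional adjoint representation of $G_y$ is then absolutely irreducible. By Burnside's theorem there are $g_1,\dots,g_9\in G_y$ such that the $\Ad(g_j)$ form a basis of $M_3(K)$. For $g\in G_y$, the nine algebraic integers
\[
\Tr(\Ad(gg_j))=\chi(gg_j)-1\in k
\]
determine $\Ad(g)$, and hence $\iota(g)$. If $\iota(g)$ is confined to a compact set, they are bounded under every embedding $k\to\mathbb C$, so they take only finitely many values. Thus $\iota(G_y)$ is discrete, and Proposition \ref{prop:product} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
We use the argument of \cite{V:survey,HT}. The maps in \eqref{eq:MF} give a unital embedding of $\Cr(G)$ into the Calkin algebra of $\bigoplus_n\mathbb C^{k_n}$. If this extension were invertible, it would have a unital completely positive lift. The compressions of the lift to the blocks $\mathbb C^{k_n}$ would be asymptotically multiplicative and asymptotically isometric. Then $\Cr(G)$ would be quasidiagonal by \cite{V:homotopy}, and $G$ amenable by Rosenberg's theorem \cite[Appendix]{Hadwin}.
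\end{proof}

\begin{remark}\label{rem:T}
Suppose that $G$ is infinite and $(F,\eta)$ is a Kazhdan pair for $G$. Along a chain as in Definition \ref{def:accessible}, an invariant unit vector for $u_{k-1}$ is $(F,\eta)$-invariant for $u_k$. So every $u_k$ has an invariant vector, and $\lambda_G$ is not accessible. Up to local isomorphism, the groups $\mathrm{SO}(n,1)$ and $\mathrm{SU}(n,1)$ are the only non-compact simple Lie groups without property (T). Lattices in the others, $\mathrm{SL}_3(\mathbb Z)$ among them, are not reached by Proposition \ref{prop:group}. We also do not know whether $\lambda_G$ is accessible for every group with the Haagerup property.
\end{remark}

\end{document}
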